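\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\eps{\varepsilon}
\newcommand{\x}{\mathbf{x}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Kak}{\mathrm{Kak}}
\newcommand{\rest}{\mathrm{rest}}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Bourgain's Condition and the Curved Kakeya Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that curved Kakeya sets in $\R^3$ have Hausdorff dimension $3$ for every H\"ormander-type phase function satisfying Bourgain's condition. No stickiness is assumed, and the curves need not be diffeomorphic to lines. The best previous bound in this generality was $7/3$. The proof extends the volume estimate of Wang--Zahl from lines to these curves.

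We also show that the discretized classical Kakeya conjecture in all dimensions is equivalent to the discretized curved Kakeya conjecture for Bourgain's condition in all dimensions.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge3$, and let $M\subset\R^n$ and $\Sigma\subset\R^{n-1}$ be open balls. For a smooth $\phi:M\times\Sigma\to\R$ put $G=\bigwedge_j\partial_{\xi_j}\nabla_\x\phi$. One calls $\phi$ a \emph{H\"ormander-type phase function} if $\nabla_\x\nabla_\xi\phi$ has rank $n-1$ and $(G\cdot\nabla_\x)\nabla_\xi^2\phi$ is nondegenerate. It satisfies \emph{Bourgain's condition} if at every point
\[
(G\cdot\nabla_\x)^2\nabla_\xi^2\phi\quad\text{is a scalar multiple of}\quad(G\cdot\nabla_\x)\nabla_\xi^2\phi .
\]
The model is the phase $\phi_{n,\rest}=x\cdot\xi+\frac12t|\xi|^2$ of the restriction problem. Bourgain \cite{Bou} and Guo--Wang--Zhang \cite{GuoWZ} showed that the oscillatory integral operator with phase $\phi$ can obey the bounds of the restriction conjecture only under this condition, and Guo--Wang--Zhang conjectured the converse. We study the Kakeya problem that underlies their conjecture.

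\subsection{Kakeya sets of curves}

The \emph{$\phi$-curves} are $\ell_{\xi,v}=\{\x:\nabla_\xi\phi(\x,\xi)=v\}$, and $\xi$ is called the \emph{direction}. A \emph{$\phi$-Kakeya set} is a set containing a nondegenerate arc of a $\phi$-curve in each direction from a set of positive measure.

\begin{conjecture}[{\cite[Conjecture 1.7]{N1}}]\label{conj}
If $\phi$ is a phase function in $\R^n$ satisfying Bourgain's condition, then every $\phi$-Kakeya set has Hausdorff dimension $n$.
\end{conjecture}

We work with a stronger, discretized statement. A $(\delta,\phi)$-tube $T$ is the $\delta$-neighborhood of a $\phi$-curve. A \emph{shading} is a measurable set $Y(T)\subset T$. Directions and shadings are confined to arbitrary fixed compact subsets of $\Sigma$ and $M$.

\begin{definition}[Assertion $\Kak(\phi)$]
For every $\eps>0$ there are $\eta,\delta_0>0$ with the following property. If $\delta\le\delta_0$, and $\T$ is a set of $(\delta,\phi)$-tubes with $\delta$-separated directions and shadings $|Y(T)|\ge\delta^{\eta}\delta^{n-1}$, then
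\[
\Big|\bigcup_{T\in\T}Y(T)\Big|\ge\delta^{\eps}\,\delta^{n-1}\#\T .
\]
\end{definition}

Wang--Zahl \cite{WZ} proved $\Kak(\phi_{3,\rest})$; see also \cite{GuthWZ}. For curves, the following was known under Bourgain's condition.
\begin{itemize}
\item The polynomial Wolff axioms of \cite{GuoWZ} and the argument of \cite{HRZ} give dimension at least $7/3$ in $\R^3$. This was the best bound for general $\phi$; see \cite{GGNSZ}.
\item Nadjimzadah \cite{N1} reduced the \emph{sticky} case of Conjecture \ref{conj} to the sticky case for lines, and so settled it in $\R^3$.
\item The theorem of Wang--Zahl applies when a diffeomorphism straightens the curves \cite{GLX,GGNSZ}. The $\tan$-example of \cite{N1} cannot be straightened. Guo--Guth--Nadjimzadah--Shen--Zhang \cite{GGNSZ} showed that the surfaces needed for Wolff's hairbrush argument exist only for families that can be straightened.
\item Nadjimzadah \cite{N2} deduced Conjecture \ref{conj} for the $\tan$-example in $\R^n$ from the classical Kakeya conjecture in $\R^{2n}$. He left open whether such a lifting exists for every $\phi$ satisfying Bourgain's condition.
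\end{itemize}

\subsection{Main results}

\begin{theorem}[Curved Kakeya in $\R^3$]\label{thm:main}
Let $\phi$ be a phase function in $\R^3$ satisfying Bourgain's condition. Then $\Kak(\phi)$ holds, and every $\phi$-Kakeya set has Hausdorff dimension $3$.
\end{theorem}

We deduce this from Theorem \ref{thm:volume}, which replaces direction separation by a curved version of the convex Wolff axioms. For $n\ge4$, Conjecture \ref{conj} contains the classical Kakeya conjecture in $\R^n$. Our second result shows that, taken over all dimensions, the discretized curved problem is no harder than the classical one.

\begin{theorem}[Classical Kakeya implies curved Kakeya]\label{thm:all}
Suppose that $\Kak(\phi_{N,\rest})$ holds for every $N$. Then $\Kak(\phi)$ and Conjecture \ref{conj} hold for every $n\ge3$ and every $\phi$ in $\R^n$ satisfying Bourgain's condition.
\end{theorem}

The proofs use $\phi$ only through the identity \eqref{eq:ABc} below. They therefore also apply to the more general families of \cite{GGNSZ} that satisfy Bourgain's condition.

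We do not prove the sharp $L^3$ bound for the curved Kakeya maximal function, which a recent preprint \cite{OAI} establishes for lines. Our argument needs shadings of density $\delta^{o(1)}$. Theorem \ref{thm:all} is conditional, and it is not a reduction within a fixed dimension.

\subsection{Outline of the argument}

Suppose that the volume estimate holds only with a loss $\delta^\sigma$, where $\sigma>0$, and take an example attaining this loss. The curves are straight inside $\delta^{1/2}$-balls, and the theorem of Wang--Zahl shows that the example is a union of $\delta\times\delta^{1/2}\times\delta^{1/2}$ slabs. Bourgain's condition provides a parallel transport of planes along curves.

The key step is that the planes of the slabs cannot be parallel along the curves (Proposition \ref{prop:parallel}). If a certain curvature is small, the example would split into thin neighborhoods of surfaces, which improves $\sigma$. If the curvature is large, the curves lift to the space of planes, where their tangents run along a twisted cubic, and the four-linear Kakeya inequality applies. It follows that the example cannot be organized into long eccentric planks. It must then be organized into thin tubes, where the straightening of \cite{N1} applies.

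The use of extremal planks, the division into thick and thin cases, and the gain from nonconcentration inside a plank are modeled on \cite{WZ,GuthWZ}. Slabs of this kind go back to Katz--{\L}aba--Tao \cite{KLT}, and extremal sequences also drive \cite{OAI}, whose results we do not use. A different multilinear gain from curvature appears in \cite{N0}. Condition (B) below is the classical torsion-free condition for path geometries \cite{Gro}; see \cite{GGNSZ} for other geometric descriptions of Bourgain's condition. The proof of Theorem \ref{thm:all} combines the lifting of polynomial curves from \cite{N2} with an order-by-order construction in the style of twistor theory.

\subsection{Organization of article}
\begin{itemize}
\item In Section \ref{sec:systems} we set up the geometry and state Theorem \ref{thm:volume}.
\item In Section \ref{sec:cover} we prove the covering lemmas.
\item In Sections \ref{sec:extremal} and \ref{sec:parallel} we study extremal examples.
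\item In Section \ref{sec:main} we prove Theorems \ref{thm:volume} and \ref{thm:main}.
\item In Section \ref{sec:all} we prove Theorem \ref{thm:all}.
\end{itemize}

\section{Systems of curves and a volume estimate}\label{sec:systems}

\subsection{Asymptotic notation}
Fix a nonprincipal ultrafilter on $\mathbb N$. In Sections \ref{sec:systems}--\ref{sec:main} the objects depend on a suppressed index, relations hold for a set of indices in the ultrafilter, and $\delta\to0$. Exponents such as $\eps$ and $\sigma$ do not depend on the index.

Write $X\la Y$ if $X\le\delta^{-\eps}Y$ for every $\eps>0$, and $X\approx Y$ if $X\la Y\la X$. Write $X\ll Y$ if $X\le\delta^\eps Y$ for some $\eps>0$. Thus either $X\la Y$ or $Y\ll X$.

We use two standard principles. The first is \emph{diagonalization}: if every finite part of a countable list of conditions can be met, then the whole list can be met. This is the meaning of ``let $\eps\to0$''. The second is that a statement about all sequences holds uniformly over families, as one sees by applying it to a worst member.

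A function is \emph{tame} if each of its derivatives is $\la1$. By interpolation, a function that is $\la1$ on a box with sides $\approx1$ is tame as soon as all its derivatives are $\la\delta^{-C}$ with the same $C$.

\subsection{Bourgain's condition as a differential equation}
Consider an equation $y''=F(t,y,y')$ with $y\in\R^2$, and write $p$ for the variable $y'$. Along a solution define $\nabla z=z'-\frac12F_pz$. The linearized equation, whose solutions we call Jacobi fields, is
\[
\nabla^2z=\mathcal Rz,\qquad \mathcal R=F_y-\tfrac12\tfrac{d}{dt}F_p+\tfrac14F_p^2 .
\]
If $y=\Gamma(t,u)$ transforms the equation into $u''=\tilde F$, then $F_p\Gamma_u=2\frac d{dt}\Gamma_u+\Gamma_u\tilde F_p$. Hence $\nabla(\Gamma_uz)=\Gamma_u\tilde\nabla z$. So the condition
\begin{equation}\tag{B}
\mathcal R\text{ is a scalar multiple of the identity}
\end{equation}
is invariant under such changes of variables, and under affine changes of $t$. A field of lines along a solution is \emph{parallel} if it is spanned by a field $e$ with $\nabla e=0$.

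Let $\phi$ satisfy Bourgain's condition, and write its curves locally as graphs $y=X(\xi,v,t)$. By \cite[Proposition 1.13 and Section 3]{N1},
\begin{equation}\label{eq:ABc}
\nabla_\xi X=-\nabla_vX\,\big(A(\xi,v)+c(\xi,v,t)B(\xi,v)\big),
\end{equation}
where $\nabla_vX$ and $B$ are invertible and $c$ is a scalar with $\partial_tc\ne0$. So $(\xi,v)\mapsto(X,\partial_tX)$ is a local diffeomorphism, and the curves are the solutions of a smooth equation $y''=F$. By \eqref{eq:ABc}, both $\Lambda=\nabla_vX$ and $c\Lambda$ solve the Jacobi equation. This gives
\begin{equation}\label{eq:dirJacobi}
\nabla\Lambda=\lambda\Lambda,\qquad\lambda=-c''/(2c'),
\end{equation}
and so $\mathcal R=\lambda'+\lambda^2$. Thus (B) holds.

\begin{definition}[Systems]
A \emph{system} is a smooth $F$ on $\cB=\{|t|\le10,\ |y|,|p|\le10^3\}$ that satisfies (B) and $\|F\|_{C^k}\to0$ for each $k$. Its \emph{curves} are the solutions with $|y(0)|,|y'(0)|\le1$. It is \emph{$\theta$-linear} if it is within $\la\theta$ on $\cB$ of a system that is linear in $(y,p)$.
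\end{definition}

In a system, the Jacobi fields along a solution are $\Lambda(t)(\alpha+c(t)\beta)$ with $\alpha,\beta\in\R^2$, where $\Lambda=I+o(1)$ and $c=t+o(1)$. A Jacobi field vanishing at time $t_1$ spans a parallel field of lines. It satisfies $\nabla z=\lambda z$ for a scalar $\lambda$ with $|\lambda|\le2/|t-t_1|$.

\subsection{Charts and planks}

\begin{definition}[Charts and planks]
A \emph{chart} is an embedding $\Gamma(s,u)=(t_0+rs,\Gamma_s(u))$ whose extension to slopes maps $\cB$ into $\cB$, and which pulls $F$ back to a system. Its \emph{length} is $r$. Its \emph{thickness} and \emph{width} are the singular values $a\le b$ of $D\Gamma_0(0)$, and $|\Gamma|=abr$. It \emph{contains} the images of the curves of the new system. It \emph{covers} $(\ell,t)$ if it contains $\ell$ and $|t-t_0|\le r$.

A \emph{plank} is a chart of length $\approx1$ with $\Gamma_s(u)=\Phi(t,bu_1,au_2)$, where the change of variables $y=\Phi(t,z)$ and its inverse are tame, $a\le b$, and $u=0$ is a solution.
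\end{definition}

A composition of charts is a chart. By Taylor's theorem, the system of a plank with $a\approx b$ is $a$-linear.

\begin{lemma}\label{lem:crit}
Let $y=\Phi(t,z)$ and its inverse be tame, and let $z''=G$ be the transformed equation. Let $\delta\la a\le b\la1$. Let $\Omega$ be a box centered on $z=z'=0$, with sides $\approx1$ in $t$, $\approx b$ in $z_1,z_1'$, and $\approx a$ in $z_2,z_2'$. Suppose that $|G_1|\la b$ and $|G_2|\la a$ on $\Omega$. Then the pairs $(\ell,t)$ whose data lie in $\frac12\Omega$ are covered by $\la1$ planks of thickness $\approx a$ and width $\approx b$.
\end{lemma}

\begin{proof}
In the variables $w=(z_1/b,z_2/a)$ the equation is tame, by interpolation. Substitute $t=t_0+\kappa s$ and $w=w_*(t)+\kappa^2u$, where $w_*$ is one of the curves. The new equation has $C^k$ norm $\la\kappa$ for each $k$. By diagonalization it is a system for a suitable $\kappa\approx1$. Finally, $\kappa^{-O(1)}$ choices of $(t_0,w_*)$ suffice.
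\end{proof}

For example, group the curves according to a $\theta$-grid in their initial data. The lemma, with $\Phi=\ell_0(t)+z$, covers each group by $\la1$ planks with $a\approx b\approx\theta$. We call these \emph{$\theta$-tubes}. An \emph{$r$-ball} is a chart $(s,u)\mapsto(t_0+rs,\,y_0+rsp_0+ru/10)$. Its system is $O(r)$.

\subsection{The volume estimate}

A \emph{configuration} consists of a system, a finite multiset $\cL$ of its curves, and a measurable set $Y\subset\cL\times[-1,1]$ with $|Y|\ga\#\cL$. A \emph{refinement} is a subset $Y'\subset Y$ with $|Y'|\ga|Y|$. Put
\[
E_\rho(Y)=\{(t,y):|y-\ell(t)|\le\rho\text{ for some }\ell\text{ with }(\ell,t)\in Y\}.
\]

Fix a point $\x_0=(t_0,y_0)$ with $|t_0|\le5$ and $|y_0|\le20$. For $|t-t_0|\ge1$ let $\zeta(\ell,t)$ be the slope at $\x_0$ of the solution joining $\x_0$ to $(t,\ell(t))$. For a rectangle $R\subset\R^2$ and an interval $I$ at distance at least $1$ from $t_0$, put
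\[
U(\x_0,R,I)=\{\ell:\zeta(\ell,t)\in R\text{ for all }t\in I\}.
\]
A \emph{fan} is such a set $U$ with $|t_0|\le2$, $I=[4,5]$, and both sides of $R$ at least $\delta$. We write $|U|=|R|$. Fans replace convex sets. Define
\[
V_\delta(\cL)=\inf_U\ |U|\frac{\#\cL}{\#(\cL\cap U)}\lesssim1 .
\]

\begin{theorem}[Volume estimate for curves]\label{thm:volume}
Every configuration satisfies $|E_\delta(Y)|\ga V_\delta(\cL)$.
\end{theorem}

Let $\sigma\in[0,2]$ be the least exponent such that every configuration satisfies
\begin{equation}\label{eq:sigma}
|E_\delta(Y)|\ga\delta^\sigma V_\delta(\cL).
\end{equation}
We must show that $\sigma=0$.

\section{Covering by planks}\label{sec:cover}

A \emph{cover} of $Y$ is a family of charts of length $\approx1$ and thickness $\ga\delta$ that covers some refinement of $Y$. Its \emph{volume} is $\sum|W|$, summed over its charts $W$.

We always normalize covers as follows. By pigeonholing, the charts have comparable dimensions. To each curve we assign some of the charts containing it, with disjoint time intervals, so that the assigned pairs still form a refinement. Write $Y_W$ for the pairs assigned to $W$, and $Y'_W=Y'\cap Y_W$. After discarding at most half of the pairs, each $Y_W$ is a configuration in the system of $W$, uniformly in $W$. We can therefore apply a result inside every chart, and the resulting refinements combine to a refinement of $Y$.

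The results of this section will also be used at resolutions $\rho\in[\delta,1]$. If $\rho\ll1$ the notation keeps its meaning, and if $\rho\approx1$ the results are trivial.

\subsection{Charts and fans}

\begin{lemma}\label{lem:X}
Let $\Gamma$ be a chart with dimensions $a,b,r$ and center $\x_0=\Gamma(0,0)$, where $|t_0|\le5$. There is a rectangle $R$ with sides $\sim a/r$ and $\sim b/r$ such that $\zeta(\ell,t)\in R$ whenever $\Gamma$ contains $\ell$, $|t|\le5$, and $|t-t_0|\ge1$.
\end{lemma}

\begin{proof}
For $|u|\le1$ consider the solution through $\Gamma(0,u)$ and $(t,\ell(t))$. Let $q(u)$ be its slope at $s=0$ in the coordinates of the chart. Varying $u$ produces Jacobi fields vanishing at $t$, so $\nabla z=\lambda z$ at $t_0$ with $|\lambda|\le2$. By the invariance of $\nabla$,
\[
dq=(\tfrac12\tilde F_p+r\lambda)\,du .
\]
We have $|u|,|q|\le1$ for $\ell$ itself. Moving $u$ linearly to $0$ gives $|q(0)|\le4$. Finally $\zeta(\ell,t)$ is the image of $q(0)$ under an affine map with linear part $r^{-1}D\Gamma_0(0)$.
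\end{proof}

\begin{lemma}\label{lem:G}
Let $R$ have sides $\delta\la a\le b\lesssim1$, and let $I\subset[-5,5]$ have length at least $1$. The pairs $(\ell,t)$ with $\ell\in U(\x_0,R,I)$ and $t\in\frac12I$ are covered by planks of thickness $\ga a$, width $\la b$, and total volume $\la ab$.
\end{lemma}

\begin{proof}
We may assume $a\ll1$. Let $z$ be the coordinate $\zeta$, moved rigidly so that $R\subset[-b,b]\times[-a,a]$, and let $z''=G$ be the equation. The curves have bounded derivatives of all orders. So interpolation gives $|z_1'|\la b$ and $|z_2'|+|z_2''|\la a$ on $I$.

Let $w_\omega$ solve $w''=G_1(t,w,0,w',0)$ with data $\omega\in\R^2$ at the midpoint of $I$. Put $g(t,\omega)=G_2(t,w_\omega,0,w_\omega',0)$. For each of our curves, $z_1$ is within $\la a$ in $C^1$ of some $w_\omega$ with $|\omega|\la b$ and $\sup_I|g(\cdot,\omega)|\la a$.

Fix a small $\eps>0$, and divide the range of $(t,\omega)$ into cubes $J\times D$ of side $\delta^\eps$. On the double of such a cube, $g$ is within $\delta$ of a polynomial $\tilde g$ of degree $O(1/\eps)$. The set
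\[
Z=\{\omega\in D:|\omega|\le\delta^{-\eps}b,\ |\tilde g(t,\omega)|\le\delta^{-\eps}a\text{ for all }t\in2J\}
\]
is semi-algebraic of complexity $O_\eps(1)$. Its boundary has dimension at most $1$. So for $b'\le\delta^{-\eps}b$ the boundary is covered by $O_\eps(\delta^{-\eps}b/b')$ discs of radius $b'$; see \cite{YC}.

Take a Whitney decomposition of $Z$, stopped at radius $\delta^{-\eps}a$. It covers $Z$ by discs with centers $\omega_i$ and radii $b_i\ge\delta^{-\eps}a$, with $\sum b_i\la\delta^{-\eps}b$. For $t\in2J$ we have $|g|\lesssim\delta^{-\eps}a$ on a large constant dilate of each disc. After subtracting $w_{\omega_i}$ from $z_1$, we therefore have $|G_1|\lesssim b_i$ and $|G_2|\lesssim\delta^{-\eps}a$ on a box of dimensions $\sim b_i$ and $\sim\delta^{-\eps}a$. The half boxes contain all our pairs. Let $\eps\to0$ and apply Lemma \ref{lem:crit}.
\end{proof}

\begin{proposition}\label{prop:cover}\leavevmode
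\begin{enumerate}
\item[(i)] Every cover has volume $\ga V_\delta(\cL)$.
\item[(ii)] Consider a fan with sides $a\le b$, or a chart of a cover with thickness $a$ and width $b$. Its curves are covered, at all times in $[-1,1]$, by planks of thickness $\ga a$, width $\la b$, and total volume $\la ab$.
\item[(iii)] Suppose that \eqref{eq:sigma} holds with exponent $\sigma'$ for all configurations in a given system. Then each of them has a cover by planks of volume $\la\delta^{-\sigma'}|E_\delta(Y)|$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:X}, the curves of a chart $W$ of a cover lie in a fan with $|U|\approx|W|$. This gives (i) and reduces (ii) to fans. For a fan, Lemma \ref{lem:G} gives planks near time $9/2$. Apply Lemma \ref{lem:X} to these, and then Lemma \ref{lem:G} with $I=[-2,2]$.

For (iii), we may assume that every curve has a set of times of measure $\ga1$ in $Y$. Put $V'=\delta^{-\sigma'-\eps}|E_\delta(Y)|$. Successively remove fans that contain at least $|U|\#\cL/V'$ of the remaining curves. If half of the curves survived, they would have $V_\delta\ge V'/2$, contrary to the hypothesis. So half of the curves lie in fans with $\sum|U|\le V'$. Apply (ii) and let $\eps\to0$.
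\end{proof}

\subsection{The linear case}
We use the following form of the theorem of Wang--Zahl.

\begin{theorem}[{\cite{WZ}, \cite[Theorem 1.1]{GuthWZ}}]\label{thm:WZ}
For every $\eps>0$ there is $\eta>0$ such that the following holds for small $\delta$. Let $\T$ be a set of straight $\delta$-tubes in a bounded part of $\R^3$, with $\delta^\eta$-dense shadings. Suppose that every convex set $K$ contains at most $\delta^{-\eta}|K|\delta^{-2}$ of them. Then $|\bigcup Y(T)|\ge\delta^{\eps}\delta^2\#\T$.
\end{theorem}

A \emph{prism} is a set of lines $\alpha+t\beta$ with $\alpha-\alpha_0,\beta-\beta_0\in R$, where $R$ is a centered rectangle with sides at least $\delta$. The lines whose tubes lie in a convex set $K$ belong to a prism with $|R|\lesssim|K|$.

\begin{proposition}\label{prop:linear}
In a $\delta$-linear system, every configuration has a cover by planks of volume $\la|E_\delta(Y)|$. If $F=O(\delta)$, the curves of each plank are within $\la\delta$ of the lines of a prism with $\approx$ the same dimensions.
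\end{proposition}

\begin{proof}
The linear system has solutions $\Lambda(t)(\alpha+c(t)\beta)$. In the coordinates $(c(t),\Lambda^{-1}y)$ our curves are within $\la\delta$ of lines; this is the straightening of \cite{N1}. After enlarging $\delta$ by a factor $\la1$, we can replace them by these lines. Again assume that every curve has a set of times of measure $\ga1$.

Put $V'=\delta^{-\eps}|E_\delta(Y)|$. Successively remove prisms containing at least $|R|\#\cL/V'$ of the remaining lines. Suppose that half of the lines survive. Then $V'<\delta^2\#\cL$, and we keep each survivor independently with probability $V'/(\delta^2\#\cL)$. It suffices to test polynomially many prisms. So by Chernoff's inequality we can obtain $\gtrsim V'\delta^{-2}$ lines, with $\la|R|\delta^{-2}$ in each prism. Theorem \ref{thm:WZ} gives $|E_\delta(Y)|\ga V'$, which is false.

Hence half of the lines lie in prisms with $\sum|R|\le V'$. In the variable $z=\Lambda^{-1}y-\alpha_0-c\beta_0$, the equation is $z''=(c''/c')z'$ up to an error $\la\delta$. So Lemma \ref{lem:crit} applies after a rotation. Let $\eps\to0$. If $F=O(\delta)$, take $\Lambda=I$ and $c=t$.
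\end{proof}

\subsection{The loss inside a plank}
The next lemma says that the loss inside a plank depends only on its thickness.

\begin{lemma}\label{lem:inside}
Let $W$ be a plank of thickness $a$ and width $b$, and let $Y_W$ be a configuration in it. Then $Y_W$ has a cover by planks of width $\la b$ and volume $\la(a/\delta)^\sigma|E_\delta(Y_W)|$.
\end{lemma}

\begin{proof}
Work in the coordinates $(s,u)$ of $W$, and let $m_0$ be the number of curves. Put $\rho=\min(\delta/a,1)$. The derivatives of $\tilde F_1$ in $u_2$ and $u_2'$ are $\la a/b$. So there is $\gamma\approx a/b$, with $\gamma\le1$, for which the distance $\gamma+|u_1-\tilde u_1|+|u_1'-\tilde u_1'|$ between two curves changes by only a bounded factor on $|s|\le1$. A $\delta$-disc corresponds to a $\gamma\rho\times\rho$ rectangle, up to factors $\approx1$. Let $\cE\approx|E_\delta(Y_W)|/|W|$ be the volume swept out by these rectangles.

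For dyadic $\theta\in[\gamma,1]$, divide the curves into \emph{groups} using a $\theta$-grid in $(u_1(0),u_1'(0))$. Divide time into intervals $J$ of length $\rho$. Over each $J$, divide each group into \emph{bunches} using a $\theta\rho\times\rho$ grid for $u$ at the center of $J$. The $\theta\rho\times\rho$ neighborhoods of the curves in a bunch sweep out volume $\lesssim\theta\rho^3$ over $J$. Call a bunch \emph{heavy} if it has at least $\delta^\eps m_0\theta\rho^2/\cE$ curves. For each $\theta$, the heavy bunches have total volume $\lesssim\delta^{-\eps}\cE$.

We claim that half of $Y_W$ lies in heavy bunches. This is C\'ordoba's argument \cite{Cor}. Otherwise let $m(s,u)$ count the $\gamma\rho\times\rho$ rectangles of the remaining pairs, so that $\int m\ga m_0\gamma\rho^2$. If the rectangles of two curves at distance $\sim\theta$ meet over $J$, then the curves lie in neighboring bunches, and they meet for time $\lesssim\gamma\rho/\theta$. Hence
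\[
\int m^2\lesssim\sum_\theta\frac{m_0}\rho\cdot\frac{\delta^\eps m_0\theta\rho^2}{\cE}\cdot\frac{\gamma\rho}\theta\cdot\gamma\rho^2\la\frac{\delta^\eps(m_0\gamma\rho^2)^2}{\cE}.
\]
Cauchy--Schwarz gives $\cE\ga\delta^{-\eps}\cE$, a contradiction.

So a refinement lies in heavy bunches with a common $\theta$. By Lemma \ref{lem:crit}, each group is covered by $\la1$ planks $W'$ of thickness $\approx a$ and width $\approx\theta b$. In the coordinates of $W'$, the $\theta\rho\times\rho$ rectangles become $\rho$-squares. Apply Proposition \ref{prop:cover}(iii) in each $W'$ at resolution $\rho$. This gives charts of thickness $\ga a\rho\approx\delta$, width $\la b$, and total volume $\la\rho^{-\sigma}\delta^{-\eps}\cE|W|$. Convert them to planks by Proposition \ref{prop:cover}(ii), and let $\eps\to0$.
\end{proof}

\section{The structure of extremal configurations}\label{sec:extremal}

From now on assume $\sigma>0$. A configuration is \emph{extremal} if
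\[
|E_\delta(Y)|\la\delta^\sigma V,\qquad V:=V_\delta(\cL).
\]
One exists: diagonalize counterexamples to \eqref{eq:sigma} with exponents $\sigma-1/k$. Refinements of an extremal configuration are extremal.

Fix an extremal configuration. Every cover has volume $\ga V$. For every refinement $Y'$ and all $\rho,\theta\in[\delta,1]$,
\begin{align}
|E_\rho(Y')|&\ga\rho^\sigma V,\label{eq:coarse}\\
\sum_{T\ \theta\text{-tube}}|E_\delta(Y'_T)|&\ga(\delta/\theta)^\sigma V.\label{eq:tubes}
\end{align}
The first bound holds because $V_\rho(\cL)\ge V$, and the second follows from Lemma \ref{lem:inside}. We call $\rho\ll1$ an \emph{extremal scale} if $|E_\rho(Y')|\la\rho^\sigma V$ for some refinement $Y'$. Then $Y'$ is an extremal configuration at resolution $\rho$, and $V_\rho(\cL)\approx V$.

\subsection{Slabs}
Put $L=\delta^{1/2}$.

\begin{lemma}\label{lem:slabs}
After a refinement, $Y$ is partitioned into sets $Y_S$ indexed by boxes $S$ of dimensions $\approx\delta\times L\times L$, with $\sum|S|\la\delta^\sigma V$. For $(\ell,t)\in Y_S$, the point $(t,\ell(t))$ lies in $S$, and the tangent to $\ell$ is within $\la L$ of the plane of $S$.
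\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:linear} in $L$-balls. This covers a refinement $Y'$ by straight $a\times b\times L$ prisms of total volume $\la\delta^\sigma V$. Thus $|E_a(Y')|\la\delta^\sigma V$, and \eqref{eq:coarse} gives $a\approx\delta$. The curves of one prism lie in $\la1$ tubes of radius $\theta=b/L$. So \eqref{eq:tubes} gives $\theta\approx1$.
\end{proof}

We call these boxes \emph{slabs}. Let $e_S\subset\R^2$ be the direction in which the plane of $S$ meets a slice $\{t=\mathrm{const}\}$.

\begin{lemma}\label{lem:broad}
Let $L\le\theta\ll1$. There is no refinement $Y'$ such that, for every slab $S$, the slopes $\ell'(t)$ with $(\ell,t)\in Y'_S$ lie in $\la1$ discs of radius $\theta$.
\end{lemma}

\begin{proof}
The curves of $Y'_S$ would lie in $\la1$ tubes of radius $\theta$. The left side of \eqref{eq:tubes} would then be $\la\sum|S|\la\delta^\sigma V$.
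\end{proof}

The following proposition is proved in Section \ref{sec:parallel}.

\begin{proposition}[The slabs are not parallel]\label{prop:parallel}
There is no refinement $Y'$ on which each curve $\ell$ has a parallel field of lines $e_\ell$ with
\begin{equation}\label{eq:parallel}
\angle(e_\ell(t),e_S)\la\delta^{1/2}\qquad\text{for all }(\ell,t)\in Y'_S .
\end{equation}
\end{proposition}

\subsection{Minimal covers}
For $r\ll1$, distribute $Y$ among boundedly overlapping $r$-balls. A \emph{cover of length $r$} consists of planks in the systems of these balls, of thickness $\ga\delta$, which together cover a refinement of $Y$. Dimensions are measured in the original coordinates. A cover of length $1$ is a cover by planks.

Fix $r$ and $\theta$, and consider the covers of length $r$ and width $\la\theta$. By diagonalization, one of them has volume $\la$ that of all the others. We call it \emph{minimal}.

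\begin{lemma}\label{lem:minimal}
Let $\{W\}$ be a minimal cover, of thickness $a$.
\begin{enumerate}
\item[(i)] It is \emph{filled}: $\sum_W|E_a(Y'_W)|\ga\sum_W|W|$ for every refinement $Y'$ of the covered pairs.
\item[(ii)] Suppose that Lemma \ref{lem:inside} holds in each $W$ with exponent $\sigma'$. Then some refinement $Y'$ of the covered pairs satisfies $|E_a(Y')|\la(a/\delta)^{\sigma'}\delta^\sigma V$. In particular, if $a\ll1$ then $a$ is an extremal scale.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply Lemma \ref{lem:inside} at resolution $a$ and use minimality.

For (ii), divide each time slice into $a$-squares. Call a square \emph{sparse} if $E_\delta(Y)$ has density at most $\delta^\eps(\delta/a)^{\sigma'}$ in its triple. Suppose that the pairs in sparse squares form a refinement $Y'$. A slice of a plank of width $b$ meets $\la b/a$ squares, so $|E_\delta(Y'_W)|\la\delta^\eps(\delta/a)^{\sigma'}|W|$. Lemma \ref{lem:inside} then gives a cover of volume $\la\delta^\eps\sum|W|$, contrary to minimality.

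So half of the covered pairs lie in the other squares. These sweep out volume $\la\delta^{-\eps}(a/\delta)^{\sigma'}|E_\delta(Y)|$. Let $\eps\to0$.
\end{proof}

\begin{lemma}\label{lem:tangent}
Let $\{W\}$ be a filled cover of length $r$, thickness $\approx\delta$, and width $b$. Put $\rho=\min(b,(r\delta)^{1/2})$. Suppose that slabs have been chosen on a set containing the covered pairs. Then there are parallel fields $e_\ell$ such that $\angle(e_\ell(t),e_S)\la\delta/\rho$ on a set of covered pairs of measure $\ga r|Y|$.
\end{lemma}

\begin{proof}
Let $e_W$ be the direction of $\partial_{z_1}\Phi$ at $(t,\ell(t))$. In the system of $W$, a parallel field starting at $(1,0)$ stays within $o(1)$ of $(1,0)$. So along each curve of $W$, the field $e_W$ is within $\la\delta/b$ of a parallel field. It suffices to show that $\angle(e_W,e_S)\la\delta/\rho$ on a refinement, and then to keep one plank for each curve.

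Otherwise we can refine so that $\angle(e_W,e_S)\sim\Theta$ with $\Theta\rho\gg\delta$. In each time slice, cut the slabs into $\delta\times\rho$ pieces. Sort the pieces into classes, each contained in a rectangle of dimensions $\approx\Theta\rho\times\rho$, by rounding their directions and positions. Call a class \emph{poor} if it has at most $\delta^\eps\Theta\rho/\delta$ pieces.

A slice of $W$ has curvature $\la1/r$. So it is covered by $\la b/\rho$ straight $\delta\times\rho$ rectangles, whose directions agree with $e_W$ to within $\la\delta/\rho$. Such a rectangle meets pieces at angle $\sim\Theta$ from only $\la1$ classes, and it meets each piece in area $\la\delta^2/\Theta$. Hence the set $Y'$ of pairs in poor classes satisfies $|E_\delta(Y'_W)|\la\delta^\eps|W|$. Since the cover is filled, $Y'$ is not a refinement.

The rectangles of the other classes sweep out volume $\la\delta^{-\eps}\sum|S|$. So a refinement $Y''$ has $|E_{\Theta\rho}(Y'')|\la\delta^{\sigma-\eps}V$. For small $\eps$ this contradicts \eqref{eq:coarse}.
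\end{proof}

\section{Proof of Proposition \ref{prop:parallel}}\label{sec:parallel}

Suppose that \eqref{eq:parallel} holds on all of $Y$. After a refinement, and possibly interchanging $y_1$ and $y_2$, the line $e_\ell(t)$ is spanned by $(1,Q)$ with $|Q|\le2$. Put $\tau=y_1'$ and $P=y_2'-Q\tau$. The plane spanned by $e_\ell$ and the tangent to $\ell$ is then $dy_2=P\,dt+Q\,dy_1$. Write $j=(t,y_1,y_2,P,Q)$, and define
\[
f(j,\tau)=(F_2-QF_1)\big(t,y,(\tau,P+Q\tau)\big),\qquad\psi=f_{\tau\tau\tau}.
\]
Parallel transport gives $Q'=\frac12f_\tau$. Differentiating $y_2'=P+Q\tau$ then gives $P'=f-\frac12\tau f_\tau$. So each curve lifts to an orbit $t\mapsto(j,\tau)$ of a vector field $\cE_1$ with bounded derivatives. Let $\cE_2=\partial_\tau$.

By \eqref{eq:parallel} and Lemma \ref{lem:slabs}, for each slab $S$ there is a point $j_S$ with
\begin{equation}\label{eq:jS}
|j(\ell,t)-j_S|\la L\qquad\text{on }Y_S .
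\end{equation}
After a refinement, either $|\psi|\approx1$ on $Y$, or $|\psi|\le\Theta$ on $Y$ for some $L\le\Theta\ll1$.

\subsection{The case of large curvature}
We use the following form of the multilinear Kakeya inequality of \cite{BCT}.

\begin{theorem}[{\cite[Theorem 7]{Guth}}]\label{thm:ML}
For every $\eps>0$ there is $\gamma>0$ such that the following holds. For $1\le i\le4$, let $\T_i$ consist of $L$-neighborhoods of $\gamma$-Lipschitz graphs over the $i$th axis of $\R^4$. Then
\[
\int_{[-1,1]^4}\prod_{i=1}^4\Big(\sum_{T\in\T_i}1_T\Big)^{1/3}\lesssim_\eps L^{4-\eps}\prod_{i=1}^4(\#\T_i)^{1/3}.
\]
\end{theorem}

Suppose that $|\psi|\approx1$. Project the lifted curves to the coordinates $(t,y_1,P,Q)$. Their velocity is
\[
\mathbf v(j,\tau)=\big(1,\ \tau,\ f-\tfrac12\tau f_\tau,\ \tfrac12f_\tau\big),
\]
and a direct computation gives $\det(\mathbf v,\mathbf v_\tau,\mathbf v_{\tau\tau},\mathbf v_{\tau\tau\tau})=\psi^2/4$. Refine so that all the points $(j,\tau)$ lie in one sufficiently small ball of radius $\approx1$. Taking divided differences, we get in this ball
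\begin{equation}\label{eq:det}
|\det(\mathbf v(j,\tau_1),\dots,\mathbf v(j,\tau_4))|\ga\prod_{i<k}|\tau_i-\tau_k| .
\end{equation}

Let $\theta=\delta^\eps$, and divide the $\tau$-axis into intervals of length $\theta^7$. Call an interval \emph{substantial} for $S$ if it carries measure at least $\theta^8|Y_S|$ of $Y_S$. The other intervals carry $O(\theta)|Y_S|$ in total. By Lemma \ref{lem:broad}, the slabs having four $\theta$-separated substantial intervals carry at least half of $Y$. Pigeonhole these intervals $I_1,\dots,I_4$, and also a cube of side $\theta^7$ containing $j_S$. The selected slabs carry measure $\ga\theta^{O(1)}\#\cL$.

Consider the lifted curves passing through a constant dilate of this cube with $\tau\in I_i$. Over the time interval of that dilate, their velocities are within $O(\theta^7)$ of a fixed vector $\mathbf v_i$. By \eqref{eq:det}, a linear map of norm $\la\theta^{-6}$ turns the four families into graphs over the four axes with Lipschitz constant $\la\theta$.

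For an $L$-cube $q\subset\R^4$, let $\mu_q=\sum|Y_S|$, summed over the selected slabs for which $j_S$ projects into $q$. By \eqref{eq:jS}, each family has $\ga\theta^8\mu_q/L$ curves passing within $\la L$ of $q$. Theorem \ref{thm:ML} gives
\[
\sum_q(\mu_q/L)^{4/3}\la\theta^{-O(1)}(\#\cL)^{4/3},\qquad\text{while}\qquad\sum_q\mu_q\ga\theta^{O(1)}\#\cL .
\]
By H\"older's inequality there are $\ga\theta^{O(1)}L^{-4}$ cubes with $\mu_q>0$, and hence at least as many slabs. Each slab has volume $\approx L^4$. So $\sum|S|\ga\theta^{O(1)}$, which for small $\eps$ contradicts $\sum|S|\la\delta^\sigma$.

\subsection{The case of small curvature}
Suppose that $|\psi|\le\Theta$ on $Y$.

\step{Step 1: Derivatives of $\psi$.}
Let $g(j,\tau)$ have bounded derivatives, and suppose that $|g|\la\Theta$ on $Y$. We claim that $|\cE_1g|+|\cE_2g|\la\Theta$ on a refinement.

For a function $g_0$ of one variable with bounded derivatives, the set
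\[
\{|g_0|\le\delta^{-\eps/2}\Theta,\ |g_0'|\ge\tfrac12\delta^{-\eps}\Theta\}
\]
is covered by $\la1$ intervals of length $\delta^{\eps/2}$. To see this, replace $g_0$ on intervals of length $\delta^{\eps'}$ by Taylor polynomials of degree $O(1/\eps')$, and let $\eps'\to0$.

Applying this along each curve shows that the pairs with $|\cE_1g|\ge\delta^{-\eps}\Theta$ do not form a refinement. Applying it to $g(j_S,\cdot)$ and using \eqref{eq:jS} and Lemma \ref{lem:broad} shows the same for $\cE_2g$. Let $\eps\to0$ to prove the claim.

Iterating and diagonalizing, we may assume that every word in $\cE_1,\cE_2$, applied to $\psi$, is $\la\Theta$ on $Y$. By Taylor's theorem there is $\kappa\approx1$ such that
\begin{equation}\label{eq:psi}
|\psi(e^{s_3\cE_2}e^{s_2\cE_1}e^{s_1\cE_2}(j,\tau))|\la\Theta\qquad\text{for }|s_1|,|s_2|,|s_3|\le\kappa
\end{equation}
at every point $(j,\tau)$ coming from $Y$.

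\step{Step 2: A surface through each curve.}
For each curve choose a pair $(\ell,t_\ell)\in Y$. We can do this so that the pairs with $\kappa'\le t-t_\ell\le\kappa/2$ form a refinement, for some $\kappa'\approx1$.

Let $(j,\tau)$ be the lift of $(\ell,t_\ell)$. The solutions $s_2\mapsto e^{s_2\cE_1}e^{s_1\cE_2}(j,\tau)$, with $|s_1|\le\kappa$, sweep out a surface $y_2=h(t,y_1)$ for $0<s_2\le\kappa$. We call them its \emph{generators}; $\ell$ is one of them. The function $h=h_\ell$ is tame for $s_2\ge\kappa'/2$. Let $\tau=g(t,y_1)$ be the slope of the generator through a point. Expanding at the common point of the generators gives
\[
|h_{y_1}|+|h_{y_1y_1}|\lesssim1,\qquad g_{y_1}=1/s_2+O(1).
\]
Varying $s_1$ produces a Jacobi field vanishing at $t_\ell$. So the tangent plane is parallel along each generator, and $(P,Q)=\nabla h$ there. Define
\[
N(t,y_1,\tau)=f(t,y_1,h,\nabla h,\tau)-(h_{tt}+2\tau h_{ty_1}+\tau^2h_{y_1y_1}).
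\]
If $z''=G$ is the equation in the coordinates $z=(y_1,y_2-h)$, then $N$ is the restriction of $G_2$ to $z_2=z_2'=0$.

We claim that $N=N_\tau=N_{\tau\tau}=0$ when $\tau=g$. We have $N=0$ because the generators lie in the surface. We have $N_\tau=0$ because $Q'=\frac12f_\tau$ and $Q=h_{y_1}$.

For the last identity we use (B). Put $\mathcal D=\partial_t+\tau\partial_{y_1}+G_1\partial_\tau$. On $z_2=z_2'=0$, the equation $\mathcal R_{21}=0$ reads
\[
\mathcal DN_\tau=2N_{y_1}+\alpha N+\beta N_\tau,\qquad\beta=\tfrac12\operatorname{tr}G_p,
\]
for some smooth $\alpha$. Differentiate in $\tau$ and set $\tau=g$. There $N_{y_1\tau}=-g_{y_1}N_{\tau\tau}$, because $N_\tau$ vanishes identically on $\tau=g$. We obtain
\[
\mathcal DN_{\tau\tau}=(-g_{y_1}+\beta-\partial_\tau G_1)N_{\tau\tau}.
\]
The quantity $\beta-\partial_\tau G_1=\frac12(\partial_{p_2}G_2-\partial_{p_1}G_1)$ involves only $F_p$ and $h_{y_1}$, so it is bounded. Thus $s_2N_{\tau\tau}$ solves a linear equation with bounded coefficient along each generator. It tends to $0$ as $s_2\to0$, since $N_{\tau\tau}=f_{\tau\tau}-2h_{y_1y_1}$ is bounded. So it vanishes, as claimed.

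Since $N_{\tau\tau\tau}=\psi$, the bound \eqref{eq:psi} now gives
\begin{equation}\label{eq:N}
|N|\la\Theta\qquad\text{for }|\tau-g|\le\kappa .
\end{equation}

\step{Step 3: Splitting into thin planks.}
Refine so that $(t,y_1,\tau)$ lies in one cube of side $\approx1$. We take it so small that every $h_\ell$ is defined, and satisfies \eqref{eq:N}, on a large constant dilate. Evaluate \eqref{eq:N} at three fixed, separated values of $\tau$. This shows that $\nabla^2h_\ell$ is within $\la\Theta$ of $\mathcal H(t,y_1,h_\ell,\nabla h_\ell)$. Here $\mathcal H$ is built from divided differences of $f$, so it is Lipschitz and does not depend on $\ell$. By Gronwall's inequality, two functions $h_\ell$ whose $1$-jets are within $\la\Theta$ at one point are within $\la\Theta$ in $C^1$ over the whole cube.

Group the curves according to a $\Theta$-grid for the $1$-jet of $h_\ell$ at the center of the cube. By \eqref{eq:N} and Lemma \ref{lem:crit}, each group is covered by $\la1$ planks $W$ of thickness $\approx\Theta$ and width $\approx1$. By \eqref{eq:jS}, each $Y_S$ meets $\la1$ groups. Hence
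\[
\sum_W|E_\delta(Y_W)|\la\sum_S|S|\la\delta^\sigma V .
\]
Lemma \ref{lem:inside} gives a cover of volume $\la\Theta^\sigma V\ll V$. This contradiction proves Proposition \ref{prop:parallel}.\qed

\section{Proof of Theorems \ref{thm:volume} and \ref{thm:main}}\label{sec:main}

We continue to assume $\sigma>0$. The next three lemmas apply to every extremal configuration.

\begin{lemma}\label{lem:scales}
There are arbitrarily small $s>0$ for which $\delta^s$ is an extremal scale.
\end{lemma}

\begin{proof}
We first find one extremal scale $\gg\delta$. Suppose that there is none. Fix slabs, and let $r=\delta^\eta$ with $\eta>0$ small. Proposition \ref{prop:cover}(iii), applied in $r$-balls, gives a cover of length $r$ and volume $\la(r/\delta)^\sigma|E_\delta(Y)|\la r^\sigma V$. Let $\{W\}$ be a minimal cover of length $r$, with no restriction on the width. By Lemma \ref{lem:minimal} it is filled, and its thickness is an extremal scale. So its thickness is $\approx\delta$. Let $b$ be its width.

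Suppose that $\theta:=b/r\la\delta^{1/2}$. The curves of each $W$ lie in $\la1$ tubes $T$ of radius $\theta$. So $\sum_T|E_\delta(Y'_T)|\la\sum|W|\la r^\sigma V$, where $Y'$ is the set of covered pairs. The system of $T$ is $\theta$-linear, and $\theta\la\delta/\theta$. So Proposition \ref{prop:linear} applies in $T$ at resolution $\delta/\theta$. It gives a cover of volume $\la r^\sigma V\ll V$, which is impossible.

Hence $b\ga r\delta^{1/2}$. Lemma \ref{lem:tangent} gives parallel fields with $\angle(e_\ell,e_S)\la\delta^{1/2}/r$ on a set of measure $\ga r|Y|$. Letting $\eta\to0$ contradicts Proposition \ref{prop:parallel}.

Now let $s_0$ be the infimum of the $s>0$ for which $\delta^s$ is extremal. If $s_0>0$, then $\delta^{s_0}$ is extremal by diagonalization. Applying the first part at resolution $\delta^{s_0}$ gives a smaller $s>0$. So $s_0=0$.
\end{proof}

\begin{lemma}\label{lem:round}
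A filled cover of length $1$ and thickness $\approx\delta$ has width $\approx\delta$.
\end{lemma}

\begin{proof}
Suppose that the width is $\gg\delta$. Choose slabs $S$ for the covered pairs. By Lemma \ref{lem:tangent}, after a refinement $\angle(e_\ell,e_S)\la\Theta$ for some $\Theta\ll1$. By Lemma \ref{lem:scales}, after a further refinement the configuration is extremal at a scale $\rho\ll1$ with $\rho\ge\max(L,\Theta^2)$. Choose slabs $S'$ at resolution $\rho$.

The $\rho$-cubes that meet at least $\delta^{-\eps}$ slabs $S'$ have total volume $\la\delta^\eps\rho^\sigma V$. By \eqref{eq:coarse} they do not carry a refinement. So we may assume that every $Y_S$ meets $\la1$ of the sets $Y_{S'}$.

If $\angle(e_S,e_{S'})\ge\delta^{-\eps}\rho^{1/2}$, then the slopes of the pairs in $Y_S\cap Y_{S'}$ lie in a disc of radius $\la\delta^\eps$. By Lemma \ref{lem:broad}, such pairs do not form a refinement. Letting $\eps\to0$, we get $\angle(e_\ell,e_{S'})\la\rho^{1/2}$ on a refinement. This contradicts Proposition \ref{prop:parallel} at resolution $\rho$.
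\end{proof}

\begin{lemma}\label{lem:thin}
If a minimal cover of length $1$ has thickness and width $\approx a\ll1$, then $a\approx\delta$.
\end{lemma}

\begin{proof}
An $a$-linear system carries no extremal configuration. Indeed, such a configuration would have an extremal scale $\rho\ge a$ by Lemma \ref{lem:scales}. Proposition \ref{prop:linear} would then give a cover of volume $\la\rho^\sigma V\ll V$.

Suppose that $a\gg\delta$. By diagonalization there is $\sigma'<\sigma$ such that \eqref{eq:sigma} holds with exponent $\sigma'$, at resolution $\delta/a$, in all $a$-linear systems. The planks of the cover have such systems. So by Proposition \ref{prop:cover}(iii) and (ii), Lemma \ref{lem:inside} holds in them with exponent $\sigma'$. Lemma \ref{lem:minimal}(ii) gives $|E_a(Y')|\ll a^\sigma V$ for some refinement, contrary to \eqref{eq:coarse}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
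We claim that every extremal configuration has a cover of volume $\la V$ by planks of thickness and width $\approx\delta$.

Let $\theta=\delta^\eta$. There are $\la\theta^{-4}$ tubes of radius $\theta$. Applying Lemma \ref{lem:inside} in each gives a cover of width $\la\theta$ and volume $\la\theta^{-4}V$. Take a minimal cover of length $1$ and width $\la\theta$, and let $a$ be its thickness. By Lemma \ref{lem:minimal}, it is filled and $a$ is an extremal scale. By Lemma \ref{lem:round} at resolution $a$, its width is $\approx a$. By Lemma \ref{lem:thin}, $a\approx\delta$. Letting $\eta\to0$ proves the claim.

Now choose an extremal scale $\rho$ with $\delta\ll\rho\ll1$, and apply the claim at resolution $\rho$. We get a cover of volume $\la V$ by planks of thickness and width $\approx\rho$. Every cover has volume $\ga V$, so this cover is minimal at resolution $\delta$. Lemma \ref{lem:thin} gives $\rho\approx\delta$, a contradiction. Hence $\sigma=0$.
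\end{proof}

Before deducing Theorem \ref{thm:main}, we record a standard reduction valid in all dimensions. Given shadings as in $\Kak(\phi)$, put $E=\bigcup Y(T)$. The points $\x$ on the curve of $T$ with $|Y(T)\cap B(\x,2\delta)|\gtrsim\delta^{n+\eta}$ have length $\gtrsim\delta^\eta$. If $E'$ is the set of all these points, then
\begin{equation}\label{eq:points}
|N_\delta(E')|\lesssim\delta^{-\eta}|E| .
\end{equation}
By pigeonholing we may work in a single coordinate patch where \eqref{eq:ABc} holds.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\Kak(\phi)$ fails, there is a sequence of examples with $\eta\to0$ and $|E|\ll\delta^2\#\T$. The proof of Lemma \ref{lem:crit}, with $a=b\approx1$, covers the $\phi$-curves by $\la1$ charts in which their equation is a system. In one of these we get a configuration with $\#\cL\ga\#\T$ and, by \eqref{eq:points}, with $|E_\delta(Y)|\la|E|$. Theorem \ref{thm:volume} and Proposition \ref{prop:cover}(iii) give a cover of volume $\la|E|$.

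Let $\Gamma$ be a chart of this cover, viewed in the original coordinates, and let $\ell$ be one of its curves. Repeat the proof of Lemma \ref{lem:X} with the $\phi$-curves that have the same direction as $\ell$. This is possible by \eqref{eq:dirJacobi}. It shows that the curve in this direction through the center of $\Gamma$ has its slope in a fixed rectangle, with sides $\ga\delta$ and area $\approx|\Gamma|$. The direction is a smooth function of that slope. So $\Gamma$ contains $\la|\Gamma|\delta^{-2}$ curves of $\T$. Summing gives $\delta^2\#\T\la|E|$, a contradiction.

Finally, $\Kak(\phi)$ implies the dimension statement in every $\R^n$. We may assume that the arcs have lengths bounded below and lie in a compact set. Cover the Kakeya set by balls of radii $2^{-k}$ with $k$ large. For some $k$, the balls of radius $\delta=2^{-k}$ contain length $\gtrsim k^{-2}$ of the arcs in a set of directions of outer measure $\gtrsim k^{-2}$. By $\Kak(\phi)$ there are $\gtrsim\delta^{-n+2\eps}$ such balls.
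\end{proof}

\section{Proof of Theorem \ref{thm:all}}\label{sec:all}

We now use ordinary quantifiers. Write $\omega=(\xi,v)$, and parameterize each curve by the function $c$ of \eqref{eq:ABc}. The idea is to recover the direction of a curve from its behavior at $c=\infty$.

\begin{proposition}[Polynomial models]\label{prop:poly}
Let $m\ge1$, and fix $\omega_0=(\xi_0,v_0)$. There is a Lipschitz map $\Psi$ from the coordinate patch to $\R^n$ with the following property. Along $\ell_\omega$,
\[
\Psi=\sum_{i=0}^ma_i(\omega)c^i+O(|\omega-\omega_0|^{m+1}),
\]
where the $a_i$ are bounded and
\[
a_m(\omega)=\chi(\omega)\,(1,\xi-\xi_0)+O(|\omega-\omega_0|^{m+1}),\qquad\chi=1+O(|\omega-\omega_0|).
\]
The bounds depend on $m$ and are locally uniform in $\omega_0$.
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1: Vector fields.}
Use $(\xi,v,c)$ as coordinates on the space of pairs $(\x,\xi)$. By \eqref{eq:ABc}, differentiation in $\xi_i$ with $\x$ fixed is
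\[
D_i=\partial_{\xi_i}+\sum_k(A+cB)_{ki}\partial_{v_k}+\mu_i\partial_c
\]
for a smooth $\mu_i$. The $\partial_{v_k}$ component of $[D_i,D_l]=0$ shows that $\mu_iB_{kl}-\mu_lB_{ki}$ is a polynomial in $c$ of degree at most $2$. Since $B$ is invertible and $n-1\ge2$, the same is true of each $\mu_i$. By an affine change of $(\xi,v)$ that only translates $\xi$, we arrange $\omega_0=0$, $A(0)=0$, and $B(0)=I$.

Taking Taylor series in $\omega$, the $D_i$ become commuting derivations of the ring $\R[c,c^{-1}][[\omega]]$. Call a series \emph{invariant} if they all annihilate it.

\step{Step 2: Invariants near finite $c$ and near $c=\infty$.}
Let $(Z,C)$ be the values of $(v,c)$ on the curve of direction $0$ through $\x$. These are coordinates in $\x$. Their Taylor series are determined recursively by $D_iZ=D_iC=0$ and by their values at $\xi=0$. So they lie in $\R[c][[\omega]]$, and
\[
Z=v-c\xi+O(|\omega|^2),\qquad C=c+O(|\omega|).
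\]

Put $w=1/c$. The matrix $(A+cB)^{-1}=w(B+wA)^{-1}$ has entries in $w\R[w][[\omega]]$. The fields $\mu_i\partial_c=-w^2\mu_i\partial_w$ have coefficients in $\R[w][[\omega]]$. So suitable combinations of the $D_i$ have the form
\[
D_k'=\partial_{v_k}+w\,(\text{a combination of }\partial_\xi,\partial_w\text{ over }\R[w][[\omega]]).
\]
They commute, because their commutators lie in their span and have no $\partial_v$ component. Solving recursively in powers of $v$ gives invariants $\Xi,W$ over $\R[w][[\omega]]$, equal to $\xi,w$ at $v=0$. They satisfy
\[
\Xi=\xi-wv+O(|\omega|^2),\qquad\Xi\equiv\xi\pmod w,\qquad W=w(1+O(|\omega|)),
\]
where $W/w\in\R[w][[\omega]]$.

\step{Step 3: Matching.}
Suppose that an invariant has lowest-order part of degree $k$ in $\omega$. This part is annihilated by each $\partial_{\xi_i}+c\partial_{v_i}$. So it is a linear combination of terms $c^i(v-c\xi)^\alpha$ with $i\in\mathbb Z$ and $|\alpha|=k$.

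If $i\ge0$, such a term is the lowest-order part of $C^iZ^\alpha$. If $i<0$, it is the lowest-order part of $W^{-i-k}(-\Xi)^\alpha$, which has degree at most $k-1$ in $c$.

Start with $H=W^{-m}(1,\Xi)$, and subtract such invariants for $k=0,\dots,m$. We obtain
\[
H=\Psi(Z,C)+H^-+O(|\omega|^{m+1}),
\]
where $\Psi$ is a polynomial map and $H^-$ has degree at most $m-1$ in $c$. The series $H$ has degree $m$ in $c$. Its leading coefficient is $\chi(\omega)(1,\xi)$ with $\chi=1+O(|\omega|)$. Truncate at order $m$ and apply Taylor's theorem to the smooth function $\Psi(Z,C)$. The construction uses only finitely many derivatives of $A$, $B$, $B^{-1}$ and $\mu$, so the bounds are uniform.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Fix $m$ and $\eps$, and let $(\T,Y)$ be as in $\Kak(\phi)$ with $\eta$ small. Put $\rho=\delta^{1/(m+1)}$. By pigeonholing, keep $\gtrsim\rho^{2(n-1)}\#\T$ tubes whose parameters are within $\rho$ of some $\omega_0$, and whose directions are $C_1\delta$-separated for a large constant $C_1$.

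Let $\Psi$ be given by Proposition \ref{prop:poly}, and let $E''$ be a suitable $O(\delta)$-neighborhood of $\Psi(E')$. By \eqref{eq:points}, $|E''|\lesssim\delta^{-\eta}|E|$. For each remaining tube, $\sum a_i(\omega)c^i\in E''$ for a set of $c$ of measure $\gtrsim\delta^\eta$.

We lift these polynomial curves to lines as in \cite{N2}, with one extra scaling parameter. Let $\lambda$ run over a $C_1\delta$-net of $[1,2]$, and let $d_0,\dots,d_{m-2}$ run over a $\delta$-net of the unit ball of $\R^n$. Put $d_{-1}=0$ and $d_{m-1}=\lambda^ma_m(\omega)$. Define a line in $\R^{nm+1}$ by
\[
z_i(s)=\lambda^ia_i(\omega)-d_{i-1}+sd_i,\qquad0\le i\le m-1 .
\]
Then $\sum_{i<m}s^iz_i(s)=\sum_{i\le m}a_i(\omega)(\lambda s)^i$.

By the formula for $a_m$, these lines have $\gtrsim\delta$-separated directions. Their number is $\gtrsim\rho^{2(n-1)}\delta^{-1-n(m-1)}\#\T$. Their $\delta$-tubes have shadings of density $\gtrsim\delta^\eta$ inside
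\[
\Big\{(z,s):|z|,|s|\lesssim1,\ \sum_{i<m}s^iz_i\in N_{O(\delta)}(E'')\Big\}.
\]
Integrating first in $z_0$, this set has volume $\lesssim\delta^{-\eta}|E|$. So, for $\eta$ small enough, $\Kak(\phi_{nm+1,\rest})$ gives
\[
|E|\gtrsim\delta^{\eps+\eta}\,\delta^{2(n-1)/(m+1)}\,\delta^{n-1}\#\T .
\]
Since $m$ and $\eps$ are arbitrary, $\Kak(\phi)$ holds. The dimension statement follows as in Section \ref{sec:main}.
\end{proof}

\end{document}
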